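\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Ent}{Ent}

\title{Laws of large numbers along geodesics in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of edges in a first-passage geodesic obeys a strong law of large numbers, in every direction of $\Z^d$, $d\ge2$, when the weights have a log-concave density. This answers a 1965 question of Hammersley and Welsh for exponential and uniform weights, among others. The empirical distribution of the weights along the geodesic also converges, as does every local statistic of the environment seen from it. Nothing is assumed about the limit shape. The proof rests on upper and lower fluctuation bounds that match up to a constant along a sequence of scales.
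\end{abstract}

\maketitle

\section{Introduction}

The passage time in first-passage percolation (FPP) grows linearly, by subadditivity. Other sums along the optimal path have no such structure, and even its number of edges has not been known to satisfy a law of large numbers for exponential weights. The obstacle is a possible first-order transition: two families of paths could travel at the same speed while having different statistics. Disorder ought to rule this out, as it does in the work of Aizenman and Wehr \cite{AW}, because the better family should change from place to place. To use this idea one must know that the fluctuations of passage times are large enough to pay for moving from one path to another. So lower bounds on fluctuations, such as the planar $\sqrt{\log n}$ bound of Bates and Chatterjee \cite{BC}, have to be brought up to the order of the upper bounds.

This paper does two things. First, it finds in each direction a sequence of scales at which the two bounds agree up to a constant (Theorem \ref{thm:fluct}). The common order is not identified, and does not need to be. Second, it uses these scales to exclude the transition and prove the law of large numbers (Theorem \ref{thm:lln}), which is the main result.

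Section \ref{sec:method} develops a method for bounding fluctuations from below, in terms of the weights along a single path. Section \ref{sec:results} defines the model, reviews earlier work and states the results. Section \ref{sec:proofs} contains their proofs.

\section{A method for lower bounds on fluctuations}\label{sec:method}

\subsection{Definitions}
Constants $c,C>0$ may change from line to line. We write $\sd$ for standard deviation and $\Ent$ for relative entropy.

We use standard facts about log-concave laws \cite{Pr,LV}. They are preserved by linear maps and by conditioning on convex sets or on coordinates. If $h$ is a concave function of a log-concave vector, then $u\mapsto\P(h\ge u)$ is log-concave; if also $h\geq0$, then $\E h^2\le C(\E h)^2$. A real log-concave $Y$ with $\sd Y=\sigma$ has maximal density between $c/\sigma$ and $1/\sigma$, and
\[
\P(|Y-\E Y|\ge u\sigma)\le Ce^{-cu},\qquad \P(\pm(Y-\E Y)\ge c\sigma)\ge c .
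\]
Hence $\log\E e^{\delta(Y-\E Y)}\ge c|\delta|\sigma-C$ for all $\delta$. There is also a $c_*>0$ such that for $|\delta|\le c_*/\sigma$ this logarithm is at most $1$, and tilting by $e^{\delta Y}$ gives a mean within $2\sigma$ of $\E Y$ and a standard deviation at most $2\sigma$. Any law with relative entropy at most $2$ with respect to that of $Y$ has mean within $C\sigma$ of $\E Y$.

\begin{defn}
Let $g$ be a log-concave density on $[0,\infty)$. For an interval $e\subset\{1,\dots,N\}$ put $S(e)=\sum_{i\in e}\omega_i$, and put $S_t=\omega_1+\dots+\omega_t$. A \emph{wall} is a constraint $S(e)\le A_e$. A \emph{wall system} $\nu$ is the law $g^{\otimes N}$ conditioned on a family of walls of positive probability. We write $\sigma=\sd(S_N)$.

A \emph{cut} of $\nu$ at $t$ is a wall system $\nu^t$, with no wall containing both $t$ and $t+1$, from which $\nu$ is obtained by imposing further walls. Its \emph{cost} is $G_t=\Ent(\nu|\nu^t)=-\log\nu^t(\text{the further walls hold})$.
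\end{defn}

Wall systems and their cuts remain such after tilting by $e^{-\delta S_N}$, or after conditioning on the weights outside a subinterval.

\begin{lemma}\label{lem:mono}
A wall system has coordinates $(S_N,U)$, with $U$ uniform on $[0,1]^{N-1}$ and independent of $S_N$, such that increasing $S_N$ by $h$ with $U$ fixed increases each $S_t$ by an amount in $[0,h]$.
\end{lemma}

\begin{proof}
As a function of $(S_0,\dots,S_N)$, the density is a product of log-concave functions of differences. So it is multivariate totally positive of order two, and invariant under adding a constant to all variables. Its marginals have both properties \cite{KR}. Thus the conditional quantiles of $S_t$ given $S_0,\dots,S_{t-1},S_N$ are nondecreasing in those variables and commute with adding a constant. Generate $S_1,S_2,\dots$ from these quantiles and use induction.
\end{proof}

\subsection{The method}
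We show that cheap cuts force $\sigma$ to be large. The first lemma says that large fluctuations in the interior can be traded for a smaller cost.

\begin{lemma}\label{lem:tilt}
Tilting by $e^{-\delta S_N}$ with $\delta=c_*/\sigma$ decreases $G_t$ by at least $(c\sd(S_t)/\sigma-C)_+$. Conditioning on the weights outside an interval containing $t$, sampled from $\nu$, does not increase $G_t$ in mean.
\end{lemma}

\begin{proof}
The second claim is the chain rule for entropy. For the first, $X=S_t$ and $Y=S_N-S_t$ are independent under $\nu^t$. By Lemma \ref{lem:mono}, applied on each side, the conditional probability of the further walls is nonincreasing in $X$ and in $Y$. So the cost $G(a,b)$ after tilting by $e^{-aX-bY}$ is nonincreasing in $a$ and in $b$. Therefore
\begin{align*}
G(0,0)-G(\delta,\delta)&\ge G(0,0)+G(\delta,\delta)-G(\delta,0)-G(0,\delta)\\
&=\log\E_\nu e^{-\delta X}+\log\E_\nu e^{-\delta Y}-\log\E_\nu e^{-\delta S_N}\ge c\delta\sd(X)-C.\qedhere
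\end{align*}
\end{proof}

The next lemma supplies such interior fluctuations. It matters that the power of $k$ exceeds $1$.

\begin{lemma}\label{lem:key}
Let $k$ be large, and split $\{1,\dots,N\}$ into $2^k$ equal blocks. Let $\sigma_a$ be the conditional standard deviation of the sum over block $a$, given the weights outside it. If the average of $\E\sigma_a$ over blocks exceeds $3\sigma/4$, then $N^{-1}\sum_t\sd(S_t)\ge ck^{5/4}\sigma$.
\end{lemma}

\begin{proof}
Rescale so that $\sigma=1$. Then $\E\sigma_a\le1$, so at least half the blocks have $\E\sigma_a\ge1/2$. Keep $K=2^{k-1}$ of them, call these \emph{good}, and number them $1,\dots,K$ from left to right. Let $X_a$ be the sum over good block $a$.

\textbf{Step 1: Forces.} Let $\rho_a$ be the mean of the maximal conditional density of $X_a$, given the weights $y$ outside its block. We claim $\rho_a\le C$. Let $p(x,y)$ be the joint density, and let $\ell(y,u)$ be the length of $\{x:p(x,y)\ge e^{-u}\}$. This is concave on the convex set where it is positive. Integrating over that set against $e^{-u}dy\,du$ gives $\int1=\rho_a$, $\int\ell=1$, and
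\[
\int\ell^2=\iiint\min\big(p(x,y),p(x',y)\big)\,dx\,dx'\,dy\ge\E\sigma_a .
\]
Since $\int\ell^2\int1\le C(\int\ell)^2$, the claim follows.

The probability $Z(A)$ of all the walls under $g^{\otimes N}$ is log-concave and nondecreasing in $A$. So there are \emph{forces} $\varphi_e\ge0$ with
\begin{equation}\label{eq:force}
Z(A+\lambda)\le Z(A)\exp\Big(\sum_e\varphi_e\lambda_e\Big)\quad\text{for all }\lambda .
\end{equation}
Lowering by $u$ all walls that contain good block $a$ removes at most a fraction $\rho_au$ of the mass. Letting $u\to0$, we see that these walls have total force at most $C$. If $|e|$ is the number of good blocks contained in $e$, then
\begin{equation}\label{eq:total}
\sum_e\varphi_e|e|\le CK .
\end{equation}

\textbf{Step 2: One Haar coefficient.} Fix an offset, let $t_q$ be the site with that offset in good block $q$, and put $y_q=S_{t_q}-\E S_{t_q}$. For a dyadic interval $Q\subset\{1,\dots,K\}$, let $Y_Q$ be the average of $y_q$ over the right half of $Q$ minus its average over the left half. Let $M\in[k^2,2k^2)$ be a power of two, and let $h=k^{-5/4}$.

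Suppose $m=|Q|/(8M)\ge2$. Pair the good blocks in positions $m,2m,\dots,Mm$ of $Q$ with those $3|Q|/8$ positions further on, and call these $2M$ blocks \emph{active}. A wall is \emph{long} if it meets at least two active blocks. If $e$ is long and does not contain all active blocks, let $\lambda_e$ be $h$ times the number that it meets. Otherwise let $\lambda_e=0$. We claim that
\begin{equation}\label{eq:haar}
\sum_e\varphi_e\lambda_e\le1\quad\Longrightarrow\quad\sd(Y_Q)\ge chM .
\end{equation}

Let $\nu^0$ be the system without the long walls. Under $\nu^0$, given the inactive weights, the active blocks are independent wall systems. Use the coordinates of Lemma \ref{lem:mono} in each, and write the density of $X_a$ as $e^{-V_a}$ with $V_a$ convex. Moving $X_a$ by $u$, with the other coordinates fixed, changes the sum in any long wall by an amount between $0$ and $u$. A long wall that meets block $a$ contains a neighboring good block, so these walls have total force at most $C$.

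Let $[l_a,r_a]$ be the interval on which $|V_a'|\le B$. If $X_a$ is at distance at least $s$ from this interval, moving it by $s$ toward the interval multiplies the $\nu^0$-density by at least $e^{Bs}$, and violates long walls by at most $s$. By \eqref{eq:force}, this situation has $\nu$-probability at most $2e^{(C-B)s}$. The probability that $X_a$ is within $s$ of $l_a$ or $r_a$ is at most $4s\rho_a$. Fix $s<1$ small and then $B$ large, so that $\nu(l_a+s\le X_a\le r_a-s)\ge0.9$.

Put $\chi_a=\min\big(s,\operatorname{dist}(X_a,\R\setminus(l_a,r_a))\big)$. For every pair $a<a'$, move $X_a$ by $\mp h\chi_a\chi_{a'}$ and $X_{a'}$ by $\pm h\chi_a\chi_{a'}$. This is a bijection. Let $\nu_\pm$ be the image of $\nu$. Then $\Ent(\nu_\pm|\nu^0)-\Ent(\nu|\nu^0)$ is the sum over pairs of the mean increment of $V_a+V_{a'}$ minus the mean log-Jacobian.

Add the expressions for the two signs. The Jacobians of a pair are $1\pm h\zeta$ with $|\zeta|\le2$, and contribute at most $Ch^2$. The second difference of $V_a$ is at most $h\,V_a''\big((X_a-h,X_a+h)\cap(l_a,r_a)\big)$, whose mean is at most $4Bh^2\rho_a$. So for one sign, say $+$, the entropy increases by at most $CMh^2\le1$.

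Let $\nu'$ be the system with bounds $A_e+\lambda_e$. Then $\nu_+$ satisfies its walls, and \eqref{eq:force} gives $\nu\le e\nu'$ and $\Ent(\nu_+|\nu')\le2$. So the means of $Y_Q$ under $\nu$ and $\nu_+$ differ by at most $C\sd_{\nu'}(Y_Q)$. By the density bounds, this is at most $C\sd_\nu(Y_Q)$. On the other hand, moving $X_a$ by $u$ at relative position $\xi\le1/2$ in $Q$ changes $Y_Q$ by $(2\xi+O(|Q|^{-1}))u$. So each pair changes $Y_Q$ by at least $h\chi_a\chi_{a'}/4$, always in the same direction. This proves \eqref{eq:haar}.

\textbf{Step 3: Summing over scales.} Among the intervals $Q$ of size $2^i$, a wall $e$ has $\lambda_e\ne0$ for at most two. For these, $2^i\le16M|e|$ and $\lambda_e\le ChM\min(1,|e|2^{-i})$. Average $\sum_e\varphi_e\lambda_e$ over $Q$ of size $2^i$ and sum over $i$. By \eqref{eq:total}, the result is at most
\[
\frac{ChM}{K}\sum_e\varphi_e\sum_{i:\,2^i\le16M|e|}\min(2^i,|e|)\le ChM\log M=o(k).
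\]
So for all but an $o(1)$ fraction of the pairs $(i,q)$, the interval $Q\ni q$ of size $2^i$ has $\sd(Y_Q)\ge ck^{3/4}$. For these, $\P(|Y_Q|\ge c'k^{3/4})\ge0.99$. Hence, for a uniform $q$, the square function $(\sum_{Q\ni q}Y_Q^2)^{1/2}$ exceeds $ck^{5/4}$ with probability at least $1/2$. Burkholder's weak-type inequality for the dyadic square function \cite{Bu} gives $K^{-1}\sum_q\E|y_q|\ge ck^{5/4}$. Finally, average over the offset.
\end{proof}

\begin{prop}\label{prop:wall}
Fix $g$, let $s_0$ be the infimum of its support, and let $A,a>0$. There are $c,\alpha>0$ with the following property. Suppose a random wall system on $N=2^j$ sites, with $j$ large, has cuts with $\E G_t\le Aj$ for all $t$, and $\E S_N\ge(s_0+a)N$. Then $\E\sigma\ge cN^\alpha$.
\end{prop}

\begin{proof}
We may assume $\E\sigma\le N^{1/4}$. Fix a large $k$ and perform $R=\lfloor j/2k\rfloor$ steps. In each step, first tilt as in Lemma \ref{lem:tilt} if the current system satisfies the hypothesis of Lemma \ref{lem:key}. Then, in either case, choose one of the $2^k$ blocks uniformly and condition on the weights outside it. After $r$ steps, let $\sigma_r$ be the standard deviation of the total, $I_r$ the number of tilts, and $m_r$ the average over sites of the mean of $\omega_t-s_0$.

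Each tilt lowers the average of $G_t$ by $ck^{5/4}$, and conditioning does not raise it in mean. So $\E I_R\le CRk^{-1/4}$. A step multiplies the mean of $\sigma_r$ by at most $2$ if it has a tilt, and by at most $3/4$ otherwise. So $\sigma_r2^{-I_r}(4/3)^{r-I_r}$ is a supermartingale.

Conditioning preserves $m_r$ in mean. A tilt changes it by at most $2\sigma_rN^{-1/2}$, and $\E\sigma_r\le2^rN^{1/4}\leq N^{3/8}$. Thus $\E m_R\ge a/2$. Given all the others, one weight has density proportional to $g(u)e^{-\theta u}1_{u\le b}$ for some $\theta\ge0$ and $b\le\infty$. Hence $m_R\le C$, and $\P(m_R\ge a/4)\ge c_1$. The pairs $(\theta,b)$ for which this density has mean at least $s_0+a/8$ form a compact set, on which the variance is bounded below. So $m_R\ge a/4$ implies $\sigma_R\ge c_2$. Here $c_1,c_2$ do not depend on $k$.

Choose $k$ so that $\P(I_R\ge R/10)\le c_1/2$. Then $\E\sigma_0\ge\frac12c_1c_2\,2^{-R/10}(4/3)^{9R/10}\ge c\,(1.2)^R$.
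\end{proof}

\section{First-passage percolation: definitions, background, and results}\label{sec:results}

Let $d\ge2$, and give the edges of $\Z^d$ i.i.d.\ weights $\omega_e$. We assume throughout that
\begin{equation}\label{eq:assume}
\omega_e\text{ has a log-concave density on }[0,\infty).
\end{equation}
Examples are the exponential, uniform and half-normal laws, and gamma laws of shape at least one. For a path $\gamma$ put $T(\gamma)=\sum_{e\in\gamma}\omega_e$, and let $T(x,y)$ be the minimum over paths from $x$ to $y$. Almost surely there is a unique minimizer $\gamma(x,y)$, the \emph{geodesic}. The shape theorem gives a norm $\mu$ with $T(0,x)=\mu(x)+o(|x|)$, where $|\cdot|$ is the $\ell^1$ norm. See \cite{ADH} for a survey.

\subsection{Averages along geodesics}
Hammersley and Welsh \cite{HW} asked whether the number of edges of $\gamma(0,ne_1)$, divided by $n$, converges. Smythe and Wierman \cite{SW} and Kesten \cite{K80} related this to the differentiability of $\mu$ when a constant is added to all weights. By concavity, this gives convergence for all but countably many values of the constant, without saying which. Differentiability can fail when the weights have atoms \cite{SZ,KRS}.

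Hoffman later asked whether the empirical distribution of the weights along the geodesic converges. Bates \cite{Ba} proved both limits for dense families of distributions by a variational method, which again does not decide a prescribed law such as the exponential. In the exactly solvable model of planar exponential last-passage percolation, Martin, Sly and Zhang \cite{MSZ} proved convergence of the whole environment seen from the geodesic. To our knowledge, no such result was known for exponential or uniform FPP in any dimension.

A \emph{local observable} is a translation-covariant family $(f_e)$, where $f_e$ is a measurable function of finitely many weights.

\begin{thm}\label{thm:lln}
Assume \eqref{eq:assume}, and let $(f_e)$ be a bounded local observable. There are constants $m_f(\hat v)$ such that almost surely, whenever $|x_n|\to\infty$ and $x_n/|x_n|\to\hat v$,
\[
\frac1{|x_n|}\sum_{e\in\gamma(0,x_n)}f_e\longrightarrow m_f(\hat v).
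\]
In particular, the number of edges of $\gamma(0,x_n)$ divided by $|x_n|$ converges, and the empirical distribution of its weights converges weakly to a deterministic law. The same limits hold along any self-avoiding paths from $0$ to $x_n$ with passage times $T(0,x_n)+o(|x_n|)$.
\end{thm}

This is a consequence of the following statement. Suppose $|f_e|\le\omega_e$. For $|b|\le1/2$, let $T^b$ be the passage time for the weights $\omega_e+bf_e$, and let $\mu^b$ be its limiting norm \cite{Bo}.

\begin{thm}\label{thm:diff}
Assume \eqref{eq:assume}. For every $\hat v$, the function $b\mapsto\mu^b(\hat v)$ is differentiable at $0$.
\end{thm}

\subsection{Fluctuations}
In the plane, Newman and Piza \cite{NP} proved a logarithmic lower bound on the variance. Fluctuations of order at least $\sqrt{\log n}$ were obtained by perturbation arguments in \cite{Ch,BC,DHHX}; see also \cite{El}. The published upper bounds for general lattice weights are of order $\sqrt{n/\log n}$ \cite{ADH}.

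Finer results have needed more structure. Alexander \cite{A23} assumes curvature of the limit shape and concentration near the scale of the standard deviation. The papers \cite{BSS,AB} treat rotationally invariant models. For planar exponential weights, the limit shape was recently shown to be strictly convex and differentiable \cite{OA}. We use none of this. Our substitute is the next theorem.

\begin{thm}\label{thm:fluct}
Assume \eqref{eq:assume}. There are $\beta,c,C>0$ such that in every direction $\hat v$ there are $r_n\to\infty$ and $H_n\ge cr_n^\beta$ for which, with $x_n$ a lattice point nearest to $r_n\hat v$ and $X_n=(T(0,x_n)-\mu(x_n))/H_n$,
\[
\P(|X_n|\ge u)\le Ce^{-cu},\qquad\P(X_n\le-c)\ge c,\qquad\P(X_n\ge0)\ge1/e .
\]
\end{thm}

Thus the standard deviation, the scale of exponential concentration and the order of fluctuations in the sense of \cite{BC} all agree along this sequence.

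\begin{remark}
We obtain no rate in Theorem \ref{thm:lln}, and Theorem \ref{thm:fluct} does not cover all scales. Log-concavity is used in an essential way.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

The argument has three stages. We first prove Theorem \ref{thm:fluct}. At the scales it provides, we construct an event of probability bounded below on which a favorable tube forces nearby geodesics through a common segment. We then show that near-optimal paths of every type must contain such segments with positive frequency, so that there is only one type.

Several ideas are borrowed. Lemma \ref{lem:chen} adapts Chen's convexity theorem \cite{Chen} and its proof by stochastic control. Lemma \ref{lem:cells}(b) is a localized form of Alexander's convex hull approximation \cite{A97}, and the localizing sets are Macbeath regions \cite{ELR}. Working at record scales follows \cite{BSS}. The last stage is a modification argument in the spirit of van den Berg and Kesten \cite{BK93}.

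\subsection{Preliminaries}
Points of $\R^d$ are rounded to the lattice when they serve as endpoints. Rounding changes the deterministic quantities below by $O(1)$, and we suppress it where that is absorbed. For a linear functional $p$, put $T_p(x,y)=T(x,y)-p\cdot(y-x)$, and similarly for paths. We say that $p$ \emph{supports} a norm at $x$ if it lies below the norm, with equality at $x$.

We use Harris's inequality and the following standard facts \cite{K86}.
\begin{itemize}
\item[(P1)] Except with probability $Ce^{-cm}$, every self-avoiding path from $0$ with at least $m$ edges has average weight at least $s_0+c$. Except with probability $Ce^{-cm}$, the geodesic $\gamma(x,y)$ has at most $C(|y-x|+m)$ edges.
\item[(P2)] (BK inequality \cite{BK85}.) Given finitely many families of paths, the least total of $T_p$ over edge-disjoint choices, one from each family, stochastically dominates the sum of independent copies of the separate minima. The probability that a decreasing event occurs twice disjointly is at most the square of its probability.
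\item[(P3)] For fixed $b$ and $K$, the maximum of $|T^b(x,y)-\mu^b(y-x)|$ over $|x|,|y|\le K\ell$ is $o(\ell)$ in probability as $\ell\to\infty$.
\end{itemize}

Define $\Lambda_\theta(x)=-\theta^{-1}\log\E e^{-\theta T(0,x)}$. It is subadditive by Harris's inequality, so $\mu_\theta(x)=\lim_n\Lambda_\theta(nx)/n\le\Lambda_\theta(x)$ exists. By (P1), $\mu_\theta$ is a norm with $c|x|\le\mu_\theta(x)\le\mu(x)$ for $\theta\le1$. Put $\delta_\theta=\mu-\mu_\theta$, which is nondecreasing in $\theta$.

\begin{lemma}\label{lem:chen}
There is $\theta_0\in(0,1/4]$ such that $\E T(0,x)+\Lambda_{4\theta}(x)\le2\Lambda_\theta(x)$ for all $\theta\le\theta_0$ and all $x$. Consequently
\begin{equation}\label{eq:chen}
\mu_\theta\ge\tfrac12(\mu+\mu_{4\theta}),\qquad\text{that is,}\qquad\delta_\theta\le\tfrac12\delta_{4\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega_e=\psi(Z_e)$, with $Z_e$ standard Gaussian and $\psi$ increasing. We first check that $\psi''\le C$. Let $h$ and $r$ be the hazard rate and reversed hazard rate of $\omega_e$, and $h_0,r_0$ those of $Z_e$. Then $h$ is nondecreasing, $r$ is nonincreasing, and $\psi'=h_0/h(\psi)=r_0/r(\psi)$. The first formula gives $\psi''\le h_0'/h(\psi)$. This is bounded for $z\ge0$, and is at most $C(1+|z|)\psi'(z)$ for $z\le0$. The second gives $\psi(0)\ge\psi(z/2)-\psi(z)\ge c|z|\psi'(z)$ for $z\le-1$.

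Restrict paths to a finite box and truncate $T$ at a constant; both are removed at the end by monotone convergence. Regard $T$ as a function of $Z$. Using the optimal path at $z+u$ as a test path,
\[
T(z+2u)+T(z)\le2T(z+u)+C\|u\|_2^2 .
\]
The Bou\'e--Dupuis formula \cite{BD} states that
\[
\Lambda_\theta=\inf_u\E\Big[T\Big(B_1+\int_0^1u_s\,ds\Big)+\frac1{2\theta}\int_0^1\|u_s\|_2^2\,ds\Big],
\]
where $B$ is a Brownian motion and $u$ ranges over adapted drifts. Use the drift $2u$ for $\Lambda_{4\theta}$. The claim follows once $C\le1/(2\theta)$.
\end{proof}

Define the direction-dependent scale
\[
F(x)=\min\{\delta_\theta(x)+1/\theta:\ \theta=4^{-j}\theta_0,\ j\ge0\}.
\]
It is at least $1$, and nondecreasing along rays. By \eqref{eq:chen} and the triangle inequality for $\mu_\theta$, respectively,
\begin{equation}\label{eq:F}
F(Kx)\le4K^{2/3}F(x)\ \ (K\ge1),\qquad F(y)\le F(x)+\mu(y)+\mu(x-y)-\mu(x).
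\end{equation}

Markov's inequality gives $\P(T(0,x)\le\mu(x)-(1+u)F(x))\le e^{-u}$. For the upper tail, put $s(x)=\E(T(0,x)-\mu(x))_+$. Since $T$ is concave in the weights, $-\log\P(T\ge u)$ is convex in $u$. Jensen's inequality then gives $\P(T\ge\E T)\ge1/e$, and $\E T\ge\mu$. Also $\P(T\ge\mu+10s)\le1/10$. By convexity,
\begin{equation}\label{eq:upper}
\P(T(0,x)\ge\mu(x)+us(x))\le Ce^{-cu}.
\end{equation}

For $|x|\ge1$ and $L\ge1$, define the symmetric convex body
\[
D_L(x)=\{u:\mu(x+u)+\mu(x-u)-2\mu(x)\le L\},
\]
with associated norm $\|\cdot\|_L$. It contains $x$ and a ball of radius $cL$, and lies in a ball of radius $C(|x|+L)$. Also $D_{KL}\subset KD_L$ for $K\ge1$. If $p$ supports $\mu$ at $x$, then $0\le\mu(y)-p\cdot y\le L$ on $x+D_L$.

\begin{lemma}\label{lem:center}
Let $p$ support $\mu$ at $x$, and suppose $\theta\le\theta_0$ and $\delta_{4\theta}(x)\le L$. There is a linear functional $r$ such that for all $w$,
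\[
|(r-p)\cdot w|\le2L\|w\|_L,\qquad\mu_\theta(w)\ge r\cdot w+cL\|w\|_L-CL .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex body of functionals $q\le\mu$ with $q\cdot x\ge\mu(x)-L$. Each satisfies $|(q-p)\cdot u|\le2L$ on $D_L$.

Suppose $\|u\|_L=1$. After changing the sign of $u$ if needed, $\mu(x+u)-p\cdot(x+u)\ge L/2$. Let $q$ support $\mu$ at $x+u$, and put $a=(p-q)\cdot x$. Then $(q-p)\cdot u\ge L/2+a$, and $p+\min(1,L/a)(q-p)\in\mathcal K$. So $\mathcal K$ has width at least $L/2$ in direction $u$.

The centroid $\bar q$ of $\mathcal K$ is at least a fraction $1/(d+1)$ of the width away from either supporting plane. Hence $\mu(x+u)-\bar q\cdot(x+u)\ge cL\|u\|_L-L$ for all $u$. Let $q\in\mathcal K$ support $\mu_{4\theta}$ at $x$, take $r=(\bar q+q)/2$, and use \eqref{eq:chen}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fluct}}

\textbf{Part 1: The lower bound.} We show that for some $\alpha\in(0,1/2]$ and all large $x\in\Z^d$,
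\begin{equation}\label{eq:poly}
\E|T(0,x)-\mu(x)|\ge c|x|^\alpha .
\end{equation}
Let $\gamma=(\gamma_0,\gamma_1,\dots)$ be a self-avoiding path from $0$ to $x$, with partial sums $S_i$. Let $A_{ij}$ be the passage time from $\gamma_i$ to $\gamma_j$ using no edge of $\gamma$. Then $\gamma$ is the geodesic exactly when $S_j-S_i\le A_{ij}$ for all $i<j$. So, given the geodesic and the weights off it, the weights on it form a wall system.

To cut it at $t$, replace each wall with $i<t<j$ by the two weaker walls $S_t-S_i\le A_{ij}$ and $S_j-S_t\le A_{ij}$. Under the cut walls, the function $\gamma_i\mapsto S_{i\wedge t}$ changes along any edge of $\gamma$, or any excursion from $\gamma$, by at most the passage time. So $\gamma$ is a geodesic up to $\gamma_t$, and likewise from $\gamma_t$ on. Thus at most one path through each possible vertex $\gamma_t$ satisfies its cut walls. Therefore
\[
\E e^{G_t}\le\sum_\gamma\P(\gamma\text{ satisfies its cut walls})\le(2t+1)^d .
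\]
Take $2^j\in(|x|/2,|x|]$, and condition also on the weights of the geodesic beyond the first $2^j$. By Lemma \ref{lem:tilt} and (P1), Proposition \ref{prop:wall} applies. Since $T(0,x)$ is conditionally log-concave, \eqref{eq:poly} follows.

\medskip
\textbf{Part 2: The upper bound.} Let $\beta=\alpha/2$. Put
\[
F^*(x)=\max\{t^{-\beta}F(tx):1/|x|\le t\le1\}
\]
for $|x|\ge1$, and $F^*=F$ otherwise. Then $F^*(x)\ge|x|^\beta$, and $F^*(tx)\le t^\beta F^*(x)$ for $1/|x|\le t\le1$. Both inequalities in \eqref{eq:F} hold for $F^*$, with an extra factor $C$. Comparing with $2\tau x$, we get
\begin{equation}\label{eq:harnack}
F^*(w)\le C\big(F^*(2\tau x)+\tau L\big)\quad\text{for }w\in\tau(x+D_L(x)).
\end{equation}
Our goal is $s\le CF^*$. We obtain it by improving an a priori constant $A\ge1$.

\begin{lemma}\label{lem:cells}
Let $p$ support $\mu$ at $x$, where $|x|\ge1$. Let $H=F^*(x)\le L$ and $0<\eps\le1$. Suppose $s(y)\le AF^*(y)$ whenever $|y|\le C(|x|+L)$.
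\begin{itemize}
\item[(a)] $\E\max_{u\in D_H/4}T_p(0,\eps(x+u))_+\le\xi:=C+CA\eps^\beta H$.
\item[(b)] Suppose $\theta\le\theta_0$, $\delta_{4\theta}(x)\le L$, and $\eta:=C\xi+C\theta^{-1}\log(2L/\eps H)\le L$. Then for all $k\ge1$,
\[
\Lambda_\theta(kx)-\mu(kx)\le k\big(C\eta-c\,\delta_\theta(x)\big)+CAL .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\eps|x|\le1$, only boundedly many points are involved. Otherwise, approximate $u$ by points $u_j$ of $2^{-j-2}$-nets for $\|\cdot\|_H$, with $u_0=0$. Travel through the points $\eps(1-2^{-j})x+\eps u_j$ until the steps have bounded length. Step $j$ lies in $\tau(x+D_H)$ with $\tau=\eps2^{-j-1}$, and there are at most $C^{j+1}$ possibilities for it. By \eqref{eq:upper} and \eqref{eq:harnack}, the largest $(T_p)_+$ among them has mean at most $C(j+1)A\tau^\beta H$. Sum over $j$.

(b) By John's theorem, $\R^d$ is tiled by \emph{cells} that are translates of a parallelepiped lying between $c\eps D_H$ and $\eps D_H/4$. Let $T_p[z,z']$ be the minimum of $T_p$ between the cells with centers $z$ and $z'$. Extend a minimizing path back to $z-\eps x$ and on to $z'+\eps x$. Part (a) and the inequalities of Harris and Jensen give
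\begin{equation}\label{eq:cell}
\E e^{-\theta T_p[z,z']}\le\exp\big(C\theta\xi-\theta(\Lambda_\theta(w)-p\cdot w)\big),\qquad w=z'-z+2\eps x .
\end{equation}

Cut the geodesic from $0$ to $Nx$ each time it has moved by $\kappa$ in the norm $\|\cdot\|_L$, where $\kappa$ is a large constant. Record the cells of the cutting points. Each piece gives a vector $w_i$ as in \eqref{eq:cell}, with at most $(CL/\eps H)^d$ possible values. We have $\E e^{-\theta T_p(0,Nx)}=\exp(\theta N\delta_\theta(x)+o(N))$. So by (P2) and a union bound, some sequence $w_1,\dots,w_m$ satisfies
\[
\sum_iw_i=(N+2\eps m)x+O(1),\qquad\sum_i\big(\Lambda_\theta(w_i)-p\cdot w_i-\eta\big)\le-N\delta_\theta(x)+o(N).
\]
For $i<m$, Lemma \ref{lem:center} gives $\Lambda_\theta(w_i)\ge r\cdot w_i+6L$ if $\kappa$ is large. Hence $5Lm-2L(N+2m)\le o(N)$, and $m\le3N$.

Divide by $N+2\eps m$, let $N\to\infty$, and apply Carath\'eodory's theorem. We obtain $d+2$ vectors with $\|w_i\|_L\le C$, and coefficients $a_i\ge0$, such that
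\[
x=\sum a_iw_i,\qquad\sum a_i\le C,\qquad\sum a_i\big(\Lambda_\theta(w_i)-p\cdot w_i\big)\le C\eta-c\,\delta_\theta(x).
\]
For a large constant $K$ and $k\ge K$, write $kx=\sum\lfloor(k-K)a_i\rfloor w_i+y$. Then $y\in K(x+D_L)$, so $\Lambda_\theta(y)-p\cdot y\le CAL$ by \eqref{eq:harnack}. Dropping the fractional parts costs at most $CL$, because $\Lambda_\theta(w_i)-p\cdot w_i\ge-CL$ by Lemma \ref{lem:center}. Subadditivity completes the proof. For $k<K$, use $s(kx)\le CAH$.
\end{proof}

Fix $n$, and let $A$ be the larger of $1$ and $\sup_{|y|\le n}s(y)/F^*(y)$. Put $k=(C_1\log2A)^{1/\beta}$, with $C_1$ large. If $|y|\le k$, then $s(y)\le Ck$.

If $k<|y|\le n$, apply Lemma \ref{lem:cells} to $x=y/k$, with $\eps=A^{-1/\beta}$, $L=CH\log2A$, and $4\theta$ the minimizer in the definition of $F(x)$. Since $H\le k^{-\beta}F^*(y)$, all vectors involved are shorter than $y$. Lemma \ref{lem:chen} gives
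\[
\E T(0,y)-\mu(y)\le2\big(\Lambda_\theta(y)-\mu(y)\big)+\delta_{4\theta}(y)\le C(k+A)k^{-\beta}(\log2A)F^*(y).
\]
The lower tail bound gives $s(y)\le\E T(0,y)-\mu(y)+CF(y)$. Hence $A\le A/2+C(\log2A)^C$, so $A\le C$ uniformly in $n$. We conclude that for all $y$,
\begin{equation}\label{eq:conc}
\P\big(|T(0,y)-\mu(y)|\ge uF^*(y)\big)\le Ce^{-cu}.
\end{equation}
From now on, Lemma \ref{lem:cells} holds with $A=C$.

\medskip
\textbf{Part 3: Record scales.} Fix $\hat v$ with $|\hat v|=1$, and let $p$ support $\mu$ at $\hat v$. By \eqref{eq:poly} and \eqref{eq:conc}, $F^*(\ell\hat v)\ge c\ell^{2\beta}$. So $\ell^{-\beta}F(\ell\hat v)$ is unbounded, and attains records at some $\ell_n\to\infty$. Dropping the index $n$, write
\[
\ell=\ell_n,\qquad v=\ell\hat v,\qquad H=F(v)=F^*(v),\qquad D=D_H(v).
\]
Choose $\theta=4^{-j}\theta_0$ in $[2/H,8/H)$. Then $\delta_\theta(v)\ge H/2$ by the definition of $F$. Applying $F(tv)\le t^\beta H$ with a small constant $t$ shows that $\delta_{4\theta}(v)\le CH$.

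Apply Lemma \ref{lem:cells}(b) with $x=M_1v$, $L=CM_1H$ and $\eps=1$. Here $\eta\le CM_1^{2/3}H$, while $\delta_\theta(x)\ge M_1H/2$. Taking $M_1$ and then $k$ large, we find a constant integer $k_0$ with $\E e^{-\theta T_p(0,k_0v)}\ge3$. Also $\E e^{-2\theta T_p(0,k_0v)}\le e^{Ck_0}$. The Paley--Zygmund inequality gives
\begin{equation}\label{eq:nondeg}
\P\big(T_p(0,k_0v)\le-cH\big)\ge c .
\end{equation}
With \eqref{eq:conc} and $\P(T\ge\mu)\ge1/e$, this proves the theorem for $r_n=k_0\ell_n$. \qed

\subsection{A tube that captures geodesics}
We keep the notation of Part 3. For $a>0$, define the nondecreasing function
\[
I(a)=\inf_{k\in\mathbb N}-\frac1k\log\limsup_{n\to\infty}\P\big(T_p(0,kv)\le-akH\big).
\]
It is finite for small $a$, by \eqref{eq:nondeg}. It is positive: by \eqref{eq:chen} there is $\theta\ge c(a)/H$ with $\delta_\theta(v)\le aH/2$, and Markov's inequality applies. Fix a continuity point $G$ with $I(G)<\infty$, and then $\eps\in(0,1/10)$ with
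\begin{equation}\label{eq:gap}
2I((1-5\eps)G)>I(G)+\eps .
\end{equation}

For fixed $M_0$, the probability that $T_p(0,M_0v)\le0$ and the geodesic leaves $RD$ tends to $0$ as $R\to\infty$, uniformly in $n$. To see this, cut the geodesic at its first exit. Use (P2), \eqref{eq:cell} and Lemma \ref{lem:center}, with $x=v$, $L=H$, cells of size comparable to $D$, and $4\theta$ the minimizer for $F(v)$. The resulting bound is $CR^d\exp(\theta H(CM_0-cR))$, and $\theta H\ge1/4$.

We may therefore fix $M_0$, $R$ and a subsequence of scales along which
\begin{equation}\label{eq:block}
\P\big(\text{some path from $0$ to $M_0v$ inside $RD$ has }T_p\le-GM_0H\big)\ge e^{-M_0(I(G)+\eps)} .
\end{equation}

Let $M$ be a large multiple of $100M_0$, and put $k=M/10$ and $Y=M^{0.9}H$. The \emph{level} of $x$ is $\lambda(x)=p\cdot x/p\cdot v$; note that $|\lambda|\le2$ on $D$. Write $T^S$ for passage times within the slab $0\le\lambda\le M$.

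The three \emph{stretches} are the segments $\{tv\}$ with $t/M$ in $[0.2,0.3]$, $[0.45,0.55]$ and $[0.7,0.8]$. The \emph{tube} is their union plus $RD$. For a stretch with levels $[a,b]$, its \emph{head} and \emph{tail} are the tube points with levels in $[a-2R,a+\eps k]$ and $[b-\eps k,b+2R]$. These six sets are the \emph{windows}.

Let $\mathcal P_i$ be the event that the translates of \eqref{eq:block} occur end to end along stretch $i$, and put $\mathcal P=\mathcal P_1\cap\mathcal P_2\cap\mathcal P_3$. This event is decreasing and depends only on edges in the tube. By Harris's inequality, $\P(\mathcal P_i)\ge e^{-k(I(G)+\eps)}$. So $\P(\mathcal P)\ge c_M>0$, uniformly in $n$. Put $\Q=\P(\cdot\,|\,\mathcal P)$.

Below, \emph{with high probability} means with probability $1-o(1)$ as $M\to\infty$, for all $n$ large depending on $M$.

\begin{prop}\label{prop:tube}
Let $s,s'$ range over $0$, $Mv$ and the points of $\{tv:0.1M\le t\le0.9M\}+RD$. Let $L(s,s')$ be the total length, measured in levels, of the stretches between $\lambda(s)$ and $\lambda(s')$.
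\begin{itemize}
\item[(a)] $\E T^S_p(0,Mv)_+\le Y$. With high probability under $\P$ and under $\Q$, we have $T^S_p(s,s')\le Y$ whenever $\lambda(s')-\lambda(s)\ge10\sqrt M$.
\item[(b)] With high probability under $\Q$, we have $T^S_p(s,s')\le-GHL(s,s')+CY$ whenever $\lambda(s)<\lambda(s')$ and $L(s,s')\ge\eps k$.
\item[(c)] With high probability under $\Q$, all geodesics from the first window to the last contain a common segment, the \emph{core}. Its endpoints are in the tube, and its displacement is $tv+u$ with $t\ge M/20$ and $u\in2RD$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Put $m=\sqrt M$. Divide the segment from $0$ to $Mv$ into steps whose length is the smaller of $m\ell$ and a small constant times the distance to the nearer end. Stop at distance $(\log\ell)^2$ from the ends, and cross the remainder by fixed paths. By \eqref{eq:conc}, the values of $(T_p)_+$ on these steps have total mean at most $Cm\cdot m^{2/3}H$.

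For $x=4mv$ we have $F^*(x)\ge m^\beta H$, and so $m^\beta D\subset D_{F^*(x)}(x)$. Thus $x+D_{F^*(x)}(x)/4$ contains $[3.5m,4.5m]v+RD$. By Lemma \ref{lem:cells}(a), the largest $(T_p)_+$ from a division point to this set ahead of it has mean at most $Cm^{2/3}H$. The same holds for the corresponding set behind it. The sum of all these variables, over division points with levels in $[0.05M,0.95M]$, has mean at most $CM^{5/6}H=o(Y)$.

By (P1), all the geodesics used stay in the slab, except with probability $e^{-c(\log\ell)^2}$. Concatenating them proves (a) for $\P$. The event is decreasing, so Harris's inequality gives it for $\Q$.

(b) Follow the paths provided by $\mathcal P$, and use (a) at the two ends and between stretches.

(c) By (P3), which also holds under $\Q$, we may assume the following:
\begin{equation}\label{eq:mono}
\parbox{0.82\textwidth}{a path between tube points whose passage time is within $\mu(v)M/100$ of the minimum has monotone levels, up to an error $M/100$.}
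\end{equation}
Indeed, the minimum is at most $\mu(v)$ times the sum of the level difference and $CR$, while a reversal of depth $h$ costs an extra $2h\mu(v)-o(\ell)$.

We claim that a geodesic between tube points meets every window lying between them. Couple $\Q$ with $\P$ so that the environments agree off the tube. In the $\P$-environment, $T_p(0,Mv)\ge-Y$ with high probability. So (a) and the triangle inequality give $T_p(s,s')\ge-3Y$ for all tube points. If a geodesic in the $\Q$-environment skipped a window, it would have consecutive tube vertices $s,s'$ on opposite sides of that window. The subpath between them uses no tube edge, so it has $T_p\ge-3Y$. This contradicts (b).

Let $\mathcal E$ be the event that some path from the head to the tail of stretch $1$, staying within $M/20$ levels of the stretch, has $T_p\le-(1-3\eps)GkH$. Extend such a path to points on the axis using (a). With $k'=\lceil k+30\sqrt M\rceil$, Harris's inequality gives
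\[
\P(\mathcal E)\le2\P\big(T_p(0,k'v)\le-(1-5\eps)Gk'H\big)\le3e^{-kI((1-5\eps)G)} .
\]
The edges involved are independent of $\mathcal P_2$ and $\mathcal P_3$. By (P2), the $\Q$-probability that $\mathcal E$ occurs twice disjointly is at most $\P(\mathcal E)^2/\P(\mathcal P_1)$. This tends to $0$ by \eqref{eq:gap}. The same holds for stretch $3$.

Now take two geodesics from the first window to the last. Both meet all six windows. By (b) and \eqref{eq:mono}, each contains a witness for $\mathcal E$. So they share an edge near stretch $1$, and likewise near stretch $3$. By uniqueness of geodesics, they coincide in between. Define the core as the part of $\gamma(0.2Mv,0.8Mv)$ between its first visits to the head and to the tail of stretch $2$. By \eqref{eq:mono}, it lies in the shared part.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diff}}
The function $b\mapsto\mu^b(\hat v)$ is concave. Let $z_+\le z_-$ be its right and left derivatives at $0$, and suppose that $\Delta=z_--z_+>0$. We choose the parameters in the order $M,b,n,b_0$.

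\medskip
\textbf{Part 1: The core is wasteful on one side.} Fix $M$ large, and then $b>0$ so small that for both signs
\begin{equation}\label{eq:b}
\mu(\hat v)\pm bz_\pm-\mu^{\pm b}(\hat v)\le c_M\Delta b/1000 .
\end{equation}
The \emph{waste} of a path from $x$ to $y$ is its $T^b$-time minus $T^b(x,y)$. Put $\tau=b\Delta M\ell/100$.

Write the displacement of the core as $w=(t-2R)v+(2Rv+u)$. Concavity in $b$ gives $\mu^b+\mu^{-b}\le2\mu$ everywhere, and $(\mu^b+\mu^{-b})(v)\le2\mu(v)-b\Delta\ell$. Hence
\[
(\mu^b+\mu^{-b})(w)\le2p\cdot w-(t-2R)b\Delta\ell+4RH .
\]
The $T^b$-time and $T^{-b}$-time of the core add up to twice its $T$-time, which is at least $2p\cdot w-o(\ell)$. So by (P3), for large $n$, its wastes for $b$ and for $-b$ add up to more than $2\tau$ with high probability.

Fix a large $n$. Replacing $f$ by $-f$ if necessary, we may assume that the core has waste greater than $\tau$ with $\Q$-probability at least $0.45$. Finally take $b_0\in(0,b)$ very small. Geodesics are unique and the tube is finite. So we may assume, with $\Q$-probability at least $0.99$, that the $T^{b_0}$-geodesics between tube points are the $T$-geodesics.

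\medskip
\textbf{Part 2: A layered model.} Let $U$ be $Mv$ rounded to the lattice, and put $W=p\cdot U$. \emph{Layer} $i$ consists of the vertices with $iW\le p\cdot x<(i+1)W$. An edge belongs to the layer of its lower endpoint. A \emph{crossing} of layer $i$ is a path that starts at a vertex of this layer adjacent to layer $i-1$, and ends on first leaving the layer, into layer $i+1$. The \emph{inner part} of a layer is its middle nine-tenths.

Call a crossing \emph{good} if each of its subpaths in the inner part minimizes $T^{b_0}$, and minimizes $T^b$ up to $\tau$, among paths in the inner part with the same endpoints. The \emph{price} of a crossing is its passage time, plus $Y$ if it is not good. Prices in different layers are i.i.d.\ up to translation by $U$.

Let $\mathcal T_j$ be the least total price of $j$ successive crossings from $0$ to $jU$. By the subadditive ergodic theorem, $\mathcal T_j/j\to t_\infty$ almost surely and in mean. We show that
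\begin{equation}\label{eq:lower}
t_\infty\ge W+0.3\,c_MY .
\end{equation}

Since $\E\mathcal T_j\ge\E T(0,jU)\ge jW$, there are infinitely many $j$ with $\E\mathcal T_{j+1}-\E\mathcal T_j\ge W-1$. Fix one, and fix $1\le i<j$. In the environment for $\mathcal T_{j+1}$, delete layer $i$ and translate the later layers by $-U$. This gives a copy $\mathcal T$ of $\mathcal T_j$, independent of layer $i$. Let $z$ be the vertex at which its optimal path passes the seam. Let $\mathcal T^-$ and $\mathcal T^+$ be its prices before and after $z$.

Place the tube with its origin at $z$. The layer differs from the slab of Proposition \ref{prop:tube} by $O(1)$ at its faces, which affects only the fixed paths at the ends. We have
\[
\mathcal T_{j+1}\le\mathcal T+T^S(z,z+U)+Y .
\]
By Proposition \ref{prop:tube}(a) and the choice of $j$, the two sides differ in mean by at most $3Y$. Also $T^S(z,z+U)\ge W-Y$ with high probability. So with probability at least $0.99$,
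\begin{equation}\label{eq:insert}
\mathcal T_{j+1}\ge\mathcal T+W-CY .
\end{equation}
Combine this with Proposition \ref{prop:tube}(a). Any admissible route from $0$ to a tube point $s$ then has price at least $\mathcal T^-+p\cdot(s-z)-CY$, not counting a penalty in layer $i$. Otherwise we could continue it through $z+U$ and contradict \eqref{eq:insert}. The symmetric bound holds for routes from $s$ to $(j+1)U$.

Now resample the edges of the tube conditionally on $\mathcal P$, and let $\pi$ be the crossing of layer $i$ by an optimal path in the new environment. By Proposition \ref{prop:tube}(b) and \eqref{eq:insert}, $\pi$ meets the tube. Let $s$ be its first tube vertex. The route up to $s$ uses no resampled edge, so it obeys the lower bound just proved. If $s$ were not in the first window, then going to $s$ through $z$ would save $G\eps kH-CY>Y$, contradicting optimality. So $s$ is in the first window. Likewise the last tube vertex $s'$ is in the last window.

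The part of $\pi$ between $s$ and $s'$ has passage time at most $T^S(s,s')+Y$. By \eqref{eq:mono}, it lies in the inner part of the layer. So do the $T^{b_0}$- and $T^b$-geodesics between tube points, since $b$ is small. If $\pi$ were good, this part would therefore be the geodesic from $s$ to $s'$. It would contain the core, and the core would have waste at most $\tau$. By Part 1, $\pi$ is not good with probability at least $0.3$.

Given the other layers, the translate of $\mathcal P$ has probability at least $c_M$. So in the original environment, the optimal crossing of layer $i$ is not good with probability at least $0.3\,c_M$. Summing over $i$ gives $\E\mathcal T_{j+1}\ge(j+1)W+0.3\,c_MY(j-1)$, which proves \eqref{eq:lower}.

\medskip
\textbf{Part 3: A cheaper route.} We contradict \eqref{eq:lower} by showing that
\begin{equation}\label{eq:cheap}
t_\infty\le W+0.1\,c_MY+o(H),
\end{equation}
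where $o(H)$ refers to $n\to\infty$. Let $\Gamma$ be the $T^{b_0}$-geodesic from $0$ to $X=N\hat v$. All statements below hold with probability tending to $1$ as $N\to\infty$. The path $\Gamma$ has at most $CN$ edges, and $T(\Gamma)\le(1+Cb_0)\mu(X)$. Since $b>b_0$,
\[
T^b(\Gamma)=\Big(1-\frac b{b_0}\Big)T(\Gamma)+\frac b{b_0}T^{b_0}(\Gamma)\le T(0,X)+\frac b{b_0}\big(T^{b_0}(0,X)-T(0,X)\big).
\]
By concavity and \eqref{eq:b}, the waste of $\Gamma$ is at most $c_M\Delta bN/1000+o(N)$.

We turn $\Gamma$ into $j=\lfloor p\cdot X/W\rfloor$ crossings. Let $z_i'$ be the vertex at which $\Gamma$ enters $\{p\cdot x\ge iW\}$ for the last time. Let $z_i$ be the first vertex of that half-space after $z_{i-1}'$. The subpaths $J_i$ from $z_i$ to $z_i'$ are edge-disjoint. Replace each $J_i$ by a fixed path with $O(1+|z_i'-z_i|)$ edges along the face of layer $i$.

The resulting crossing is good if the piece of $\Gamma$ from $z_i'$ to $z_{i+1}$ has waste at most $\tau$. The wastes of disjoint pieces add up to at most that of $\Gamma$. So at most $(0.1\,c_M+o(1))j$ crossings are not good.

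There are at most $\ell^{Cj}$ choices for all the endpoints $z_i,z_i'$, and the new paths lie in different layers. By a Chernoff bound, they have total weight at most $C\sum_i|z_i'-z_i|+Cj\log\ell$. Joining the two ends to $0$ and $jU$ costs $O(j+b_0N)+o(N)$, by the shape theorem. As $H\ge\ell^\beta$ and $b_0$ is as small as we like, it remains to show that
\begin{equation}\label{eq:returns}
\sum_i|z_i'-z_i|=o(H)\,j .
\end{equation}
It suffices to prove this for one of finitely many translates of the system of layers, since they all have the same $t_\infty$.

Call a subpath of $\Gamma$ with displacement $w$ a \emph{return} if $p\cdot w\le C$. Each $J_i$ is a return. We claim that for fixed $m\ge2$ and small $b_0$, any $N/m$ or fewer disjoint returns satisfy
\begin{equation}\label{eq:ret}
\sum|w|\le C(\log m)F(m\hat v)N/m .
\end{equation}
Let $4\theta$ be the minimizer for $F(m\hat v)$, and let $q$ support $\mu_{4\theta}$ at $\hat v$. The returns cut $\Gamma$ into at most $3N/m$ pieces, with displacements $w_i$. There are at most $m^{CN/m}$ possible sequences $(w_i)$. So (P2) gives
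\[
T(\Gamma)\ge\sum_i\mu_\theta(w_i)-C(\log m)N/(\theta m).
\]
By \eqref{eq:chen}, every piece has $\mu_\theta(w)\ge\frac12(p+q)\cdot w$, and every return has $\mu_\theta(w)\ge\frac12(p+q)\cdot w+c|w|-C$. Summing, and comparing with the upper bound on $T(\Gamma)$, proves \eqref{eq:ret}.

Put $\ell'=\ell^{0.9}$, and consider the translates of the layers by multiples of $\ell'\hat v$, up to one period. Call $J_i$ \emph{shallow} if $p\cdot x$ varies along it by less than $c\ell'$, and \emph{deep} otherwise.

For small $c$, the shallow subpaths of all the translates are disjoint. Apply \eqref{eq:ret} with $m=c\ell'$, and choose the best translate. Its shallow subpaths have total displacement at most $C(\log\ell)F(\ell'\hat v)\,j$. This is $o(H)j$, because $F(\ell'\hat v)\le\ell^{-0.1\beta}H$.

Each deep subpath contains a return with $|w|\ge c\ell'$. For $m=\ell^{1.2}$ we have $(\log m)F(m\hat v)=o(\ell')$ by \eqref{eq:F}. So \eqref{eq:ret} shows that there are fewer than $N/m$ deep subpaths. By \eqref{eq:ret} again, their total displacement is at most
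\[
C(\log\ell)(m/\ell)^{2/3}HN/m=o(H)\,j .
\]
This proves \eqref{eq:returns}, and hence \eqref{eq:cheap}. For large $n$, this contradicts \eqref{eq:lower}. Therefore $\Delta=0$. \qed

\subsection{Proof of Theorem \ref{thm:lln}}
First suppose $|f_e|\le\omega_e$. Let $\gamma_n$ be paths from $0$ to $x_n$ with $T(\gamma_n)=T(0,x_n)+o(|x_n|)$. For $b\in(0,1/2]$,
\[
\frac{T^b(0,x_n)-T(\gamma_n)}b\le\sum_{e\in\gamma_n}f_e\le\frac{T(\gamma_n)-T^{-b}(0,x_n)}b .
\]
Almost surely the shape theorem holds for all rational $b$. Divide by $|x_n|$, let $n\to\infty$, and then let $b\to0$. By Theorem \ref{thm:diff}, the averages converge to $\partial_b\mu^b(\hat v)|_{b=0}$.

For bounded $f$, apply this to a multiple of $f_e\min(1,\omega_e/\eta)$. The error is at most $\|f\|_\infty$ times the number of edges of $\gamma_n$ with $\omega_e<\eta$. By path counting, all sufficiently long self-avoiding paths from $0$ have a proportion $o(1)$ of such edges as $\eta\to0$. By (P1), $\gamma_n$ has $O(|x_n|)$ edges. So the limit exists.

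The choice $f_e=1$ gives the length. The choices $f_e=1_{\omega_e\le t}$, for rational $t$, give the empirical distributions. These are tight because $T(\gamma_n)=O(|x_n|)$. \qed

\begin{thebibliography}{99}\small
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{A97} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).
\bibitem{A23} K. S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. arXiv:2001.08736.
\bibitem{AB} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 Years of First-Passage Percolation}. AMS, 2017.
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: Concentration and scaling relations. Preprint, 2023. See also arXiv:2604.01214.
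\bibitem{Ba} E. Bates. Empirical measures, geodesic lengths, and a variational formula in first-passage percolation. \emph{Mem. Amer. Math. Soc.} 293 (2024).
\bibitem{BC} E. Bates and S. Chatterjee. Fluctuation lower bounds in planar random growth models. arXiv:1810.03656.
\bibitem{BK85} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{BK93} J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{Bo} D. Boivin. First passage percolation: the stationary case. \emph{Probab. Theory Related Fields} 86 (1990).
\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26 (1998).
\bibitem{Bu} D. L. Burkholder. Martingale transforms. \emph{Ann. Math. Statist.} 37 (1966).
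\bibitem{Ch} S. Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47 (2019).
\bibitem{Chen} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.
\bibitem{DHHX} M. Damron, J. Hanson, C. Houdr\'e and C. Xu. Lower bounds for fluctuations in first-passage percolation for general distributions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).
\bibitem{El} D. Elboim. Small ball probabilities for the passage time in planar first-passage percolation. arXiv:2406.10971.
\bibitem{ELR} G. Ewald, D. G. Larman and C. A. Rogers. The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space. \emph{Mathematika} 17 (1970).
\bibitem{HW} J. M. Hammersley and D. J. A. Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In \emph{Bernoulli--Bayes--Laplace Anniversary Volume}, Springer, 1965.
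\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{K80} H. Kesten. On the time constant and path length of first-passage percolation. \emph{Adv. Appl. Probab.} 12 (1980).
\bibitem{K86} H. Kesten. Aspects of first passage percolation. Lecture Notes in Math. 1180, Springer, 1986.
\bibitem{KRS} A. Krishnan, F. Rassoul-Agha and T. Sepp\"al\"ainen. Geodesic length and shifted weights in first-passage percolation. \emph{Comm. Amer. Math. Soc.} 3 (2023).
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{MSZ} J. B. Martin, A. Sly and L. Zhang. Convergence of the environment seen from geodesics in exponential last-passage percolation. arXiv:2106.05242.
\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
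\bibitem{OA} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
\bibitem{Pr} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).
\bibitem{SW} R. T. Smythe and J. C. Wierman. \emph{First-Passage Percolation on the Square Lattice}. Lecture Notes in Math. 671, Springer, 1978.
\bibitem{SZ} J. M. Steele and Y. Zhang. Nondifferentiability of the time constants of first-passage percolation. \emph{Ann. Probab.} 31 (2003).
\end{thebibliography}

\end{document}
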